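\documentclass[a4paper,11pt]{article}

\usepackage[top=28mm,bottom=28mm]{geometry}
\usepackage[english]{babel}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\Osh}{\mathcal O}
\newcommand{\Ish}{\mathcal I}
\newcommand{\mm}{\mathfrak m}
\newcommand{\lt}{\otimes^{\mathbf L}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
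\DeclareMathOperator{\Ho}{H}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\title{A universality result for Gorenstein ideals of codimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For Gorenstein ideals of codimension at most four, the multiplication on the minimal free resolution has only a few possible forms modulo the maximal ideal, and the Poincar\'e series of the quotient ring is rational. We show that both statements fail in codimension five. Every system of decomposable alternating forms occurs as the multiplication. Moreover, the Hilbert series of every finitely presented graded algebra generated in degree one is encoded in the Poincar\'e series of an Artinian Gorenstein algebra in five variables. Without the Gorenstein condition, four variables suffice. As an application we obtain transcendental Poincar\'e series in both cases, so the known bounds on the codimension which guarantee rationality are sharp.
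\end{abstract}

\section{Introduction}

Buchsbaum and Eisenbud (\cite{BE}) found the structure of Gorenstein ideals of codimension 3 by putting a multiplication on the minimal free resolution. The same tool underlies much of what is known beyond this case. Reid (\cite{Reid}) used it to describe the syzygy matrix in codimension 4, and Stenger (\cite{Stenger}) used it to show that Gorenstein algebras of any odd codimension have, under a birationality assumption, resolutions with a symmetric or alternating middle map.

Modulo the maximal ideal the multiplication becomes the product of the Tor algebra, and in small codimension this algebra has been classified. For Gorenstein ideals of codimension 4 this was done by Kustin and Miller (\cite{KM}). For arbitrary ideals with a resolution of length 3 it was done by Weyman (\cite{Weyman}) and by Avramov, Kustin and Miller (\cite{AKM}). In both cases there is a short list of normal forms. These lists answer the question of Serre and Kaplansky positively in their range: the Poincar\'e series of a local ring is rational if its embedding codepth, that is, embedding dimension minus depth, is at most 3, or if it is 4 and the ring is Gorenstein (\cite{JKM}, \cite{AKM}, \cite{Weyman}).

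In general the answer is negative. Anick (\cite{Anick82}) constructed a ring of embedding dimension 5 with an irrational Poincar\'e series, and B{\o}gvad (\cite{Bogvad}) obtained Gorenstein examples, of considerably larger codimension, as trivial extensions. To our knowledge, the first cases not covered by the classification, namely codepth 4 and Gorenstein rings of codimension 5, have remained open. Rationality is known there for almost complete intersections of codimension 4 (\cite{KP}) and for compressed Gorenstein rings of socle degree different from 3 (\cite{RS}). On the other hand, the Poincar\'e series of modules over a ring of codimension 4 need not have a common denominator (\cite{Roos05}), and the multiplication on the resolution of a Gorenstein ring of codimension 5 cannot always be made associative (\cite{Srinivasan}; see also \cite{Nelson}).

In this article we settle both cases. We show that the multiplication can be prescribed with so much freedom that it encodes the Hilbert series of an arbitrary finitely presented algebra generated in degree one.

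Throughout, $k$ is an infinite field of any characteristic, and $(-)^\ast$ denotes the graded $k$-dual. We first fix some terminology.

\begin{definition}
Let $S$ be a standard graded polynomial ring over $k$ with homogeneous maximal ideal $\mm$, and let $R=S/I$ for a homogeneous ideal $I\subseteq \mm^2$. The \textit{Tor algebra} of $R$ is $\Tor^S(R,k)$. It is the homology algebra of the Koszul complex $K^R$ of $R$. We say that $\Tor_i^S(R,k)_{i+d}$ lies in \textit{strand} $d$. The \textit{Poincar\'e series} of $R$ is
\[ P_R(t)=\sum_{i\geq 0}\dim_k\Tor_i^R(k,k)\,t^i .\]
The Hilbert series of a graded vector space $G$ is written $H_G(z)$.
\end{definition}

\begin{definition}
A \textit{commutator system} $(A,W)$ consists of a finite-dimensional vector space $A\neq 0$ and a space $W\subseteq\bigwedge^2A^\ast$ of alternating forms such that $W$ is spanned by decomposable forms $a\wedge b$, and no nonzero vector lies in the radical of all forms in $W$. We write $W^\perp\subseteq\bigwedge^2A$ for the annihilator of $W$. We denote by $U_W$ the quotient of the tensor algebra on $A^\ast$ by the relations $ab-ba$ with $a\wedge b\in W$.
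\end{definition}

Our main results are the following two theorems.

\begin{theorem}\label{thm_mult}
Let $(A,W)$ be a commutator system. Then there are Artinian standard graded $k$-algebras $R_4$ and $R_5$ of embedding dimension $4$ and $5$, with $R_5$ Gorenstein, whose Tor algebras both have the following property. There is a decomposition $\Tor_1=A\oplus A'$ such that $A'\cdot\Tor_1=0$ and the multiplication $\bigwedge^2A\rightarrow\Tor_2$ has kernel $W^\perp$.
\end{theorem}

\begin{theorem}\label{thm_main}
Let $G$ be a finitely presented graded associative $k$-algebra generated in degree one. Then there are Artinian standard graded $k$-algebras $R_4$ and $R_5$ of embedding dimension $4$ and $5$, with $R_5$ Gorenstein, and Laurent polynomials $p_4,p_5,q\in\Z[t,t^{-1}]$ with $q\neq 0$, such that
\[ \frac{(1+t)^c}{P_{R_c}(t)}=p_c(t)+q(t)\,H_G(t^2)\qquad\text{for } c=4,5. \]
\end{theorem}

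\begin{corollary}\label{cor_sharp}
All Noetherian local rings of embedding codepth $c$ have a rational Poincar\'e series if and only if $c\leq 3$. All Gorenstein local rings of codimension $c$ have a rational Poincar\'e series if and only if $c\leq 4$. Beyond these bounds there are Artinian examples with a transcendental Poincar\'e series over every infinite field.
\end{corollary}

\begin{remark}
The idea behind Theorem \ref{thm_mult} is easiest to see in four variables. Choose skew lines $L_j\subset\PP^3$ and two coprime forms $g_j,h_j$ of the same large degree on each of them. Since the lines are disjoint, the restrictions of a form to the $L_j$ can be prescribed independently. So we can find a space of forms $A$ with $f|_{L_j}=a_j(f)g_j+b_j(f)h_j$ for $f\in A$, where $a_j,b_j\in A^\ast$ are arbitrary. The complete intersection $(g_j,h_j)$ on $L_j$ then detects the form $a_j\wedge b_j$ in the Tor algebra. In three variables this fails, because lines in $\PP^2$ meet. To reach Gorenstein rings we will carry out the construction for a set of points in $\PP^4$.
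\end{remark}

\begin{remark}
The new ingredient is the geometric construction in Section \ref{sec_points}. The homological part adapts known methods, which we reprove in the form we need. The first formula in Lemma \ref{lem_cube} is a graded version of L\"ofwall's formula (\cite{Lofwall}). Passing to a trivial extension by the dual is B{\o}gvad's idea (\cite{Bogvad}), and encoding algebras by semidirect products of Lie algebras follows Jacobsson (\cite{Jacobsson}; see also \cite{AG}). Holonomy Lie algebras of hyperplane arrangements have decomposable relations, and irrational series attached to arrangements were found by Roos (\cite{Roos08}).
\end{remark}

\begin{notation}
For an augmented differential graded (DG) algebra $K$ and a DG module $M$ we set $P^K_M(t)=\sum_n\dim_k\Ho_n(M\lt_Kk)\,t^n$. We write $K\simeq K'$ if $K$ and $K'$ are connected by quasi-isomorphisms of augmented DG algebras; then $P^K_k=P^{K'}_k$. The symbol $\Sigma$ is the homological shift, and $K\ltimes M$ is the trivial extension, in which $M^2=0$.
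\end{notation}

We begin with a situation in which the Tor algebra determines the Poincar\'e series. Degree arguments of this kind are familiar from the study of Golod and compressed rings, see for instance \cite{RS}.

\begin{proposition}\label{prop_formal}
Let $R=S/I$ with $I\subseteq\mm^2$, let $e=\dim S$ and $K=K^R$.
\begin{enumerate}
\item[(i)] We have $P_R(t)=(1+t)^eP^K_k(t)$.
\item[(ii)] Assume that $I\subseteq\mm^{m+1}$ and $R_d=0$ for $d>2m$, where $m\geq 2$. Then there are quasi-isomorphisms of DG algebras $K\leftarrow K'\rightarrow\Ho(K)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The acyclic closure $R\langle X\rangle$ of $k$ is a minimal free resolution by the theorem of Gulliksen and Schoeller (\cite{Avramov98}, Theorem 6.3.5). It is semifree over $K=R\langle X_1\rangle$, where $X_1$ consists of the $e$ variables of degree one. Hence $\Tor^R(k,k)=k\langle X\rangle$ and $\Ho(k\lt_Kk)=k\langle X_{\geq2}\rangle$.

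(ii) Write $K^d=\bigwedge S_1\otimes R_d$. The differential maps $K^d$ to $K^{d+1}$, and the homology at $K^d$ is the strand $d$. Apart from $k$, the homology lies in the strands $m,\ldots,2m$. Let $V$ be spanned by bihomogeneous cycles which represent a basis of the strands $m,\ldots,2m-1$, and let $E\subseteq K^{2m-1}$ be a graded complement of the cycles. Set
\[ K'=k\oplus V\oplus E\oplus K^{2m}. \]
A product of two elements of the last three summands lies in $K^{2m}$. Thus $K'$ is a DG subalgebra, and by construction it has the same homology as $K$. Since $3m-1>2m$, the last three summands annihilate $E$. So the map $K'\rightarrow\Ho(K)$ which kills $E$ and sends every cycle to its class is multiplicative. It is a quasi-isomorphism.
\end{proof}

In Section \ref{sec_points} we construct points in $\PP^4$ whose Artinian reduction satisfies the assumptions of (ii) and has a prescribed Tor algebra. Section \ref{sec_gor} turns these points into a Gorenstein ideal of codimension 5. In Section \ref{sec_proof} we compute both Poincar\'e series and choose the commutator system which belongs to a given algebra $G$. Corollary \ref{cor_sharp} is proved in Section \ref{sec_ex}.

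\section{Prescribing the Multiplication on the Minimal Free Resolution}\label{sec_points}

In this section $S=k[x_0,\ldots,x_4]$, and $(A,W)$ is a fixed commutator system.

\begin{proposition}\label{prop_points}
For every sufficiently large $m$ there is a finite reduced subscheme $Z\subset\PP^4$ whose homogeneous coordinate ring $Q=S/I$ and Tor algebra $B=\Tor^S(Q,k)$ have the following properties.
\begin{enumerate}
\item[(i)] $I\subseteq\mm^{m+1}$, and there is a linear non-zerodivisor $\ell$ on $Q$ such that $\bar Q=Q/\ell Q$ vanishes in all degrees $d>2m$.
\item[(ii)] There is a bigraded decomposition $B=k\oplus A\oplus T$ with $A\subseteq B_1$, $A\cdot A\subseteq T$ and $T\cdot B_{\geq1}=0$. The multiplication $\bigwedge^2A\rightarrow T$ has kernel $W^\perp$.
\end{enumerate}
\end{proposition}

We construct $Z$ in four steps. Complete intersections in planes will produce the products, points on rational curves will impose the linear relations which define $A$, and further points will remove all equations of small degree.

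\medskip\noindent\textit{Step 1: linear algebra.}
Choose pairs $(a_j,b_j)$, $j=1,\ldots,N$, of linearly independent elements of $A^\ast$ such that the forms $a_j\wedge b_j$ span $W$ and such that \emph{every pair occurs twice in the list}. As $W$ has no common radical, the map
\[ \iota=(a_j,b_j)_j\colon A\longrightarrow\bigoplus_{j=1}^Nk^2 \]
is injective. Choose nonzero linear forms $\rho_1,\ldots,\rho_r$ with common kernel $\iota(A)$. Let $\rho_{ij}$ be the restriction of $\rho_i$ to the $j$-th summand, and set $J_i=\{j\mid\rho_{ij}\neq0\}$ and $n_i=|J_i|$.

\medskip\noindent\textit{Step 2: planes and curves.}
Choose general planes $\Pi_1,\ldots,\Pi_N\subset\PP^4$. Any two of them meet in a single point $p_{jj'}$, and no three meet. For $j\in J_i$ choose distinct $k$-points $q_{ij}\in\Pi_j$ which lie on no other plane. Then choose pairwise disjoint curves $C_1,\ldots,C_r$, each isomorphic to $\PP^1$, such that $C_i$ meets the planes exactly in the points $q_{ij}$, $j\in J_i$, and is not tangent to them.

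Such curves exist by a dimension count. Consider the maps $\PP^1\rightarrow\PP^4$ of a large degree which take the values $q_{ij}$ at $n_i$ fixed parameters. One can prescribe their derivatives at these parameters and their $1$-jets at any two further parameters. Hence a general such map is an embedding, is not tangent to the planes, and has no further point on a given subvariety of codimension at least two.

Let $e_i=\deg C_i$, and let $Y_0$ be the reduced union of the planes and the curves. At each singular point of $Y_0$ exactly two components meet, and their intersection there is a reduced point. Therefore a section of $\Osh_{Y_0}(d)$ is the same as a collection of sections on the components which agree at the points $p_{jj'}$ and $q_{ij}$. We now fix any $m\geq N+r+4$ for which the ideal sheaf $\Ish_{Y_0}$ is $(m+1)$-regular.

\medskip\noindent\textit{Step 3: points on the curves and on the planes.}
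Let $\Gamma_i\subset C_i$ be a set of $(m+1)e_i-n_i+2$ rational points different from the $q_{ij}$. The line bundle $\Osh_{C_i}(m+1)(-\Gamma_i)$ has degree $n_i-2$. So the values of its sections at the $n_i$ points $q_{ij}$ fill a hyperplane whose equation involves each of the $n_i$ values. We trivialize the fibres of $\Osh(m+1)$ at the $q_{ij}$ in such a way that this equation reads
\begin{equation}\label{eq_sum}
\sum_{j\in J_i}s(q_{ij})=0.
\end{equation}
On $\Pi_j$ choose forms $g_j,h_j$ of degree $m+1$ which vanish at all points $p_{jj'}$ and satisfy
\begin{equation}\label{eq_values}
(\alpha g_j+\beta h_j)(q_{ij})=\rho_{ij}(\alpha,\beta)\qquad\text{for all }(\alpha,\beta)\in k^2\text{ and all $i$ with }j\in J_i.
\end{equation}
These conditions prescribe values at fewer than $N+r$ points. They leave the differentials at the $p_{jj'}$, and the $1$-jets at any further point, unrestricted. Also $g_j$ and $h_j$ do not both vanish at $q_{ij}$. Hence for a general choice the curves $g_j=0$ and $h_j=0$ meet transversally. Their intersection is a finite reduced scheme $Z_j\subset\Pi_j$.

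\medskip\noindent\textit{Step 4: the remaining points.}
We have $H^1(\Ish_{Y_0}(m))=0$. Add rational points outside $Y_0$ one at a time, each imposing a new condition on forms of degree $m$, until no such form is left. This gives a finite set $\Gamma$ such that $Y=Y_0\cup\Gamma$ satisfies
\[ H^0(\Ish_Y(m))=H^1(\Ish_Y(m))=0. \]
Adding points does not change $H^i$ for $i\geq2$, so $\Ish_Y$ is $(m+1)$-regular. In particular every section of $\Osh_Y(d)$ with $d\geq m$ is the restriction of a form. We define $Z\subset Y$ as the reduced scheme
\[ Z=Z_1\cup\cdots\cup Z_N\cup\Gamma_1\cup\cdots\cup\Gamma_r\cup\Gamma, \]
and we let $I$ be its homogeneous ideal.

\begin{lemma}\label{lem_low}
We have $I_d=0$ for $d\leq m$. There is a surjective linear map $\pi\colon I_{m+1}\rightarrow A$ with
\[ f|_{\Pi_j}=a_j(\pi f)\,g_j+b_j(\pi f)\,h_j\qquad\text{for all } f\in I_{m+1}\text{ and all }j. \]
\end{lemma}

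\begin{proof}
The ideal of $Z_j$ in $\Pi_j$ is $(g_j,h_j)$. So a form $f\in I_m$ vanishes on all planes. On $C_i$ it then has $(m+1)e_i+2>me_i$ zeros, hence it vanishes on $C_i$ too. Thus $f\in H^0(\Ish_Y(m))=0$, and the first claim follows.

For $f\in I_{m+1}$ write $f|_{\Pi_j}=\alpha_jg_j+\beta_jh_j$. By \eqref{eq_sum} and \eqref{eq_values}, the vector $(\alpha_j,\beta_j)_j$ is killed by every $\rho_i$, so it lies in $\iota(A)$. This defines $\pi$. Conversely, start with a vector in $\iota(A)$. The sections $\alpha_jg_j+\beta_jh_j$ agree at the points $p_{jj'}$, where they vanish. Their values at the $q_{ij}$ satisfy \eqref{eq_sum}, so they extend to sections on the $C_i$ which vanish on $\Gamma_i$. Together with the value $0$ on $\Gamma$ we obtain a section of $\Osh_Y(m+1)$ which vanishes on $Z$. It is the restriction of a form $f\in I_{m+1}$.
\end{proof}

Let $\ell$ be a linear form which vanishes at no point of $Z$ and at none of the $q_{ij}$. Let $\HH$ be the corresponding hyperplane and $\bar S=S/\ell S$. We denote by $Q^{(j)}$ the homogeneous coordinate ring of $Z_j$, and by $\bar Q$ and $\bar Q^{(j)}$ the reductions of $Q$ and $Q^{(j)}$ modulo $\ell$. The ring $\bar Q^{(j)}$ is the quotient of the coordinate ring of the line $L_j=\Pi_j\cap\HH$ by two coprime forms of degree $m+1$. Its socle degree is $2m$.

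\begin{lemma}\label{lem_high}
The natural map $\bar Q_d\rightarrow\bigoplus_j\bar Q^{(j)}_d$ is bijective for $d\geq m+3$.
\end{lemma}

\begin{proof}
The scheme $Y\cap\HH$ is the disjoint union of the lines $L_j$ and the finite schemes $C_i\cap\HH$. Its ideal sheaf in $\HH$ is $(m+1)$-regular. Hence the restrictions of a form in $\bar S_d$ to the $L_j$ can be prescribed arbitrarily, which gives surjectivity.

For injectivity, let $\bar f\in\bar S_d$ map to zero in every $\bar Q^{(j)}$. Choose forms $\sigma_j\in(g_j,h_j)$ of degree $d$ on $\Pi_j$ with $\sigma_j|_{L_j}=\bar f|_{L_j}$. They vanish at the $p_{jj'}$. The line bundle $\Osh_{C_i}(d)(-\Gamma_i)$ has degree
\[ (d-m-1)e_i+n_i-2\ \geq\ n_i+e_i-1 . \]
So it has a section which agrees with $\sigma_j$ at $q_{ij}$ for all $j\in J_i$, and with $\bar f$ on $C_i\cap\HH$. As before, these sections and the value $0$ on $\Gamma$ come from a form $f\in I_d$. The difference $\bar f-f|_\HH$ vanishes on $Y\cap\HH$. Since $H^1(\Ish_Y(d-1))=0$, it is the restriction of a form which vanishes on $Y$, hence on $Z$. Therefore $\bar f$ is zero in $\bar Q$.
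\end{proof}

The surjections $Q\rightarrow Q^{(j)}$ induce homomorphisms of Tor algebras $\phi_j\colon B\rightarrow B^{(j)}$. As $Q^{(j)}$ is a complete intersection, $B^{(j)}$ is an exterior algebra. Its generators are the classes of the two linear equations of $\Pi_j$ and the classes $\gamma_j,\eta_j$ of $g_j,h_j$. By Lemma \ref{lem_low}, an element $f\in I_{m+1}=(B_1)_{m+1}$ satisfies
\begin{equation}\label{eq_image}
\phi_j(f)=a_j(\pi f)\gamma_j+b_j(\pi f)\eta_j.
\end{equation}
The next lemma is the reason for listing each pair twice.

\begin{lemma}\label{lem_syz}
For $i\geq2$ and all $j$ we have $\phi_j\bigl((B_i)_{i+m}\bigr)=0$.
\end{lemma}

\begin{proof}
Consider first a linear syzygy $\sum_lx_lf_l=0$ with $f_l\in I_{m+1}$. Its restriction to $\Pi_j$ is
\[ \Bigl(\sum_la_j(\pi f_l)x_l\Bigr)g_j+\Bigl(\sum_lb_j(\pi f_l)x_l\Bigr)h_j=0. \]
Since $g_j,h_j$ are coprime of degree at least two, both linear forms vanish on $\Pi_j$. They also vanish on the second plane which belongs to the same pair $(a_j,b_j)$. The two planes span $\PP^4$, so both linear forms are zero. Hence every $f_l$ lies in the ideal $I_{\Pi_j}$ of $\Pi_j$.

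A class in $(B_i)_{i+m}=\Tor_{i-1}^S(I,k)_{i+m}$ is represented by a Koszul cycle in $\bigwedge^{i-1}S_1\otimes I_{m+1}$. Contracting this cycle with $i-2$ coordinate covectors gives a linear syzygy, and every coefficient of the cycle occurs in such a contraction. So all coefficients lie in $I_{\Pi_j}$. The image of the class under $\phi_j$ therefore comes from $\Tor_{i-1}^S(I_{\Pi_j},k)_{i+m}$. This space is zero, because $I_{\Pi_j}$ is generated by linear forms.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_points}]
Part (i) follows from Lemmas \ref{lem_low} and \ref{lem_high}. As $B$ is also the Tor algebra of $\bar Q$ over $\bar S$, the ideal $B_{\geq1}$ lies in the strands $m,\ldots,2m$, and
\[ (B_i)_{i+2m}=\operatorname{coker}\Bigl(\textstyle\bigwedge^{i+1}\bar S_1\otimes\bar Q_{2m-1}\rightarrow\bigwedge^{i}\bar S_1\otimes\bar Q_{2m}\Bigr). \]
The same description holds for $B^{(j)}$ and $\bar Q^{(j)}$. Since $2m-1\geq m+3$, Lemma \ref{lem_high} shows that $(\phi_j)_j\colon B\rightarrow\bigoplus_jB^{(j)}$ is injective on the strand $2m$.

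Choose a section of $\pi$ and use it to regard $A$ as a subspace of $(B_1)_{m+1}$. Let $T$ be the sum of $\ker\pi$ and of all bigraded components of $B_{\geq1}$ other than $(B_1)_{m+1}$. Strands add under multiplication. So a product of two bihomogeneous elements of $B_{\geq1}$ vanishes unless both lie in the strand $m$, and in that case it is determined by its images under the $\phi_j$. By \eqref{eq_image} and Lemma \ref{lem_syz}, every $\phi_j$ kills the part of $T$ in the strand $m$. This proves $T\cdot B_{\geq1}=0$. Finally, for $f,f'\in A$ we have $ff'\in B_2\subseteq T$ and
\[ \phi_j(ff')=(a_j\wedge b_j)(f,f')\,\gamma_j\eta_j . \]
As $\gamma_j\eta_j\neq0$, the kernel of $\bigwedge^2A\rightarrow T$ is $W^\perp$.
\end{proof}

\section{The Gorenstein Case}\label{sec_gor}

We keep $Q$, $\ell$ and $B$ as in Proposition \ref{prop_points}. Dividing the coordinate ring of a set of points by a canonical ideal is a standard way to produce Artinian Gorenstein algebras (\cite{Boij}). To control the Koszul complex of the quotient we multiply the ideal by $\ell$, a device which goes back to Shamash (\cite{Shamash}).

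\begin{proposition}\label{prop_double}
There is an Artinian Gorenstein graded quotient $R$ of $Q$ of embedding dimension $5$ such that
\[ K^R\simeq B\ltimes\Sigma^5B^\ast . \]
\end{proposition}

\begin{proof}
The ring $Q$ is reduced and Cohen--Macaulay of dimension one. Hence its canonical module is, up to a twist, isomorphic to a homogeneous ideal $J\subseteq\mm Q$. The same is true for $\ell J$. So $R=Q/\ell J$ is Artinian and Gorenstein (\cite{BH}, Proposition 3.3.18), and it has embedding dimension $5$ because $\ell J\subseteq\mm^2Q$.

Let $K=K^Q$, and let $M=JK=K\otimes_QJ$, a DG ideal of $K$. Then $K^R=K/\ell M$. Choose $\epsilon\in\bigwedge^1S_1\subset K_1$ with $\partial\epsilon=\ell$, and define
\[ \Phi\colon K\ltimes\Sigma M\longrightarrow K/\ell M,\qquad (x,\Sigma y)\longmapsto x+\epsilon y. \]
This is a chain map, as $\partial(\epsilon y)=\ell y-\epsilon\,\partial y$, and it is multiplicative, as $\epsilon^2=0$. Consider the exact sequence
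\[ 0\rightarrow M\xrightarrow{\ \ell\ }K\rightarrow K/\ell M\rightarrow0. \]
For a cycle $y\in M$ we have $\ell y=\partial(\epsilon y)$. So the first map is zero in homology, and the connecting homomorphism sends the class of $\epsilon y$ to the class of $y$. It follows that $\Phi$ is a quasi-isomorphism.

Now let $\bar K=K/(\ell,\epsilon)$ be the Koszul complex of $\bar Q$. Since $\ell$ is regular on $Q$ and on $J$, the maps $K\rightarrow\bar K$ and $M\rightarrow\bar K\otimes_{\bar Q}J/\ell J$ are quasi-isomorphisms. Up to a twist, $J/\ell J$ is the canonical module $\bar Q^\ast$ of $\bar Q$. By the self-duality of the exterior algebra on four generators, $\bar K\otimes_{\bar Q}\bar Q^\ast\cong\Sigma^4\bar K^\ast$ as DG $\bar K$-modules. Therefore $K^R\simeq\bar K\ltimes\Sigma^5\bar K^\ast$.

Finally, Proposition \ref{prop_formal}(ii) gives quasi-isomorphisms $\bar K\leftarrow K'\rightarrow B$. Their duals $\bar K^\ast\rightarrow K'^\ast\leftarrow B^\ast$ are quasi-isomorphisms of DG $K'$-modules. Hence
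\[ \bar K\ltimes\Sigma^5\bar K^\ast\simeq K'\ltimes\Sigma^5\bar K^\ast\simeq K'\ltimes\Sigma^5B^\ast\simeq B\ltimes\Sigma^5B^\ast.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_mult}]
Take $R_4=\bar Q$ and $R_5=R$. For $R_4$ the claim holds with $A'=T\cap B_1$ by Proposition \ref{prop_points}. The Tor algebra of $R_5$ is $B\ltimes\Sigma^5B^\ast$, and its component of degree one is $B_1\oplus B_4^\ast$. The product $B_1\otimes B_4^\ast\rightarrow B_3^\ast$ is obtained by dualizing $B_1\otimes B_3\rightarrow B_4$, which is zero. So we can take $A'=(T\cap B_1)\oplus B_4^\ast$.
\end{proof}

\section{Proof of Theorem \texorpdfstring{\ref{thm_main}}{1.4}}\label{sec_proof}

We first express the Poincar\'e series of $\bar Q$ and $R$ through the Hilbert series of $U=U_W$. Let $B=k\oplus A\oplus T$ be as in Proposition \ref{prop_points}, and set
\[ v=\dim A,\qquad u=H_U(t^2),\qquad \tau(t)=\sum_i\dim(T\cap B_i)\,t^i . \]
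In the Gorenstein case we will need the condition
\[ (\ast)\qquad U\text{ contains a regular sequence of two central elements of degree one.} \]

\begin{lemma}\label{lem_cube}
We have
\[ \frac1{P^B_k}=\frac{1+t}{t\,u}-\frac1t+vt-t\,\tau(t). \]
If $(\ast)$ holds, then $P^B_{B^\ast}=\bigl(\tau(t^{-1})-v+t^2\bigr)\,P^B_k$.
\end{lemma}

\begin{proof}
We compute $\Tor^B$ for the associative algebra $B$ and keep track of two further gradings. One is the homological grading of $B$. A class of degree $i$ in $\Tor^B_n$ has \textit{total degree} $n+i$, and the series in the statement count total degrees. The other is the \textit{weight}, for which $k$, $A$, $T$ have weights $0$, $1$, $2$.

The relations of $U$ are the image of the dual $T^\ast\rightarrow A^\ast\otimes A^\ast$ of the multiplication. So $U_n^\ast\subseteq A^{\otimes n}$ is the subspace killed by multiplying any two adjacent factors. Let $X$ be the complex of free left $B$-modules with $X_n=B\otimes U_n^\ast$, whose differential multiplies the first factor of $U_n^\ast$ into $B$. It is the direct sum of $k\subset X_0$ and of the complexes
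\[ 0\rightarrow U_{n+2}^\ast\rightarrow A\otimes U_{n+1}^\ast\rightarrow T\otimes U_n^\ast\qquad(n\geq-1), \]
which are exact by the description of $U^\ast$. Let $C_n\subseteq T\otimes U_n^\ast$ be a graded complement of the image. Then $C=\bigoplus C_n$ is a subcomplex of $X$ with zero differential which is annihilated by $B_{\geq1}$, and $X/C\rightarrow k$ is a quasi-isomorphism. The space $U_n^\ast$ has total degree $2n$. So the generating series of $C$ is
\[ C(t)=\tau(t)\,u-v\,u+\frac{u-1}{t^2}. \]
For a right $B$-module $M$ we get a long exact sequence
\begin{equation}\label{eq_les}
\cdots\rightarrow\bigl(\Tor^B(M,k)\otimes C\bigr)_n\xrightarrow{\ \theta\ }\Ho_n(M\otimes_BX)\rightarrow\Tor^B_n(M,k)\rightarrow\cdots .
\end{equation}
Let $w$ be the lowest weight of $M$, and suppose that $\Ho_n(M\otimes_BX)$ is concentrated in weight $n+w$ for all $n$. The source of $\theta$ has weights at least $n+w+2$, so $\theta=0$. If $D_M(t)$ is the generating series of $\Ho(M\otimes_BX)$, then \eqref{eq_les} gives $P^B_M=D_M+t\,C\,P^B_M$, that is,
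\begin{equation}\label{eq_PM}
P^B_M=\frac{D_M}{1-t\,C}.
\end{equation}
For $M=k$ the complex $M\otimes_BX=U^\ast$ has zero differential. Hence \eqref{eq_PM} applies with $D_k=u$, and the first formula follows.

For $M=B^\ast$ we have $w=-2$. The complex $B^\ast\otimes_BX$ is dual to
\begin{equation}\label{eq_dual}
0\rightarrow U\rightarrow A\otimes U\rightarrow T\otimes U,
\end{equation}
which arises by applying $\Hom_U(-,U)$ to the exact sequence
\[ U\otimes T^\ast\rightarrow U\otimes A^\ast\rightarrow U\rightarrow k\rightarrow0. \]
The regular sequence in $(\ast)$ annihilates $k$, so $\Ext^0_U(k,U)=\Ext^1_U(k,U)=0$, and \eqref{eq_dual} is exact. Thus $\Ho_n(B^\ast\otimes_BX)$ is the kernel of $T^\ast\otimes U_n^\ast\rightarrow A^\ast\otimes U_{n-1}^\ast$, which has weight $n-2$. The image of this map has dimension $v\dim U_{n-1}-\dim U_{n-2}$ and accounts for a subspace of total degree $2n-2$ in the source. Therefore $D_{B^\ast}=(\tau(t^{-1})-v+t^2)\,u$, and \eqref{eq_PM} gives the second formula.
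\end{proof}

\begin{proposition}\label{prop_series}
Let $\beta(t)=\sum_{i=1}^4\dim B_i\,t^i$. Then
\begin{equation}\label{eq_P4}
\frac{(1+t)^4}{P_{\bar Q}(t)}=1-t\,\beta(t)+\frac{1+t}{t}\Bigl(\frac1{H_U(t^2)}-1+vt^2\Bigr).
\end{equation}
If $(\ast)$ holds, then the Gorenstein ring $R$ of Proposition \ref{prop_double} satisfies
\begin{equation}\label{eq_P5}
\frac{(1+t)^5}{P_R(t)}=\frac{(1+t)^4}{P_{\bar Q}(t)}-t^6\beta(t^{-1})+vt^5+vt^6-t^8.
\end{equation}
\end{proposition}

\begin{proof}
We have $\beta=\tau+vt$, and $P_{\bar Q}=(1+t)^4P^B_k$ by Proposition \ref{prop_formal}. So \eqref{eq_P4} is the first formula of Lemma \ref{lem_cube}.

For $M=\Sigma^5B^\ast$ we recall the formula for a trivial extension (compare \cite{Gulliksen}). The bar construction of $B\ltimes M$ splits according to the number $j$ of factors from $M$. The $j$-th summand is $\Sigma^j(k\lt_BM\lt_B\cdots\lt_BM\lt_Bk)$, with $j$ copies of $M$. As $B$ is graded-commutative and $M$ is a symmetric bimodule, $M\lt_Bk$ is a complex on which $B$ acts through $k$. So this summand contributes $(tP^B_M)^jP^B_k$. Summing over $j$ and using Propositions \ref{prop_formal}(i) and \ref{prop_double}, we get
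\[ \frac{(1+t)^5}{P_R}=\frac{1-tP^B_M}{P^B_k}=\frac1{P^B_k}-t^6\,\frac{P^B_{B^\ast}}{P^B_k}. \]
Now \eqref{eq_P5} follows from the second formula of Lemma \ref{lem_cube}.
\end{proof}

It remains to see that the algebras $U_W$ are as complicated as arbitrary finitely presented algebras. The difficulty is that each relation has to be a single commutator of linear forms. We achieve this with one auxiliary generator $\xi$, which splits a sum into its terms.

\begin{proposition}\label{prop_encode}
Let $G=F/\mathfrak r$, where $F=k\langle x_1,\ldots,x_g\rangle$ with $g\geq1$ and $\deg x_i=1$, and where $\mathfrak r$ is a homogeneous ideal generated in degrees at most $d$, with $d\geq1$. Put $s=\dim G_d$ and $h(z)=\sum_{n\geq d}\dim G_n\,z^{n-d+1}$. Then there is a commutator system $(A,W)$ satisfying $(\ast)$ such that
\[ \frac1{H_{U_W}(z)}=(1-z)^2\Bigl((1-gz)^2\bigl(1-h(z)\bigr)-z-2gs\,z(1-2z)\Bigr). \]
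\end{proposition}

\begin{proof}
\textit{A module with linear relations.}
Let $V_0=k\langle x_1,\ldots,x_g\rangle\otimes k\langle y_1,\ldots,y_g\rangle$. It acts on $F$ and on $G$, with $x_i$ as left multiplication by $x_i$, and $y_i$ as right multiplication by $x_i$. The $V_0$-module $F_{\geq d}$ is generated by $F_d$, and it is defined by the relations
\[ x_i\cdot[\omega x_j]=y_j\cdot[x_i\omega],\qquad\omega\text{ a word of length }d-1. \]
Indeed, these relations allow us to eliminate all $y_j$, and $F_{\geq d}$ is a free left $F$-module on $F_d$. The submodule $\mathfrak r_{\geq d}$ is generated by $\mathfrak r_d$. Hence $M=G_{\geq d}$, regraded so that $H_M=h$, has generators $n_1,\ldots,n_s$ of degree one and finitely many defining relations of the form
\begin{equation}\label{eq_rel}
\sum_{\lambda,l}c_{\lambda l}\,\lambda\,n_l=0,\qquad c_{\lambda l}\in k,
\end{equation}
where $\lambda$ runs through the $2g$ variables $x_i,y_i$.

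\medskip\noindent\textit{Splitting the relations.}
Let $\mathfrak g$ be the Lie algebra with generators $x_i,y_i,\xi$ of degree one and relations $[x_i,y_j]=0$. Its enveloping algebra $V$ is the free product of $V_0$ and $k[\xi]$. It is a domain, it is free over $V_0$, and $1/H_V=(1-gz)^2-z$. The words without a subword $y_jx_i$ form a basis of $V$. Comparing last letters, we see that $V\lambda\cap V\xi=0$ for every $\lambda$.

Let $\tilde M$ be the $V$-module with generators $n_l$ and $n_{\lambda l}$ of degree one and relations
\begin{equation}\label{eq_split}
\lambda\,(n_{\lambda l}-n_l)=0,\qquad(\xi-\lambda)\,n_{\lambda l}=0,\qquad\xi\sum_{\lambda,l}c_{\lambda l}\,n_{\lambda l}=0,
\end{equation}
with one relation of the third kind for each relation \eqref{eq_rel}. The first two kinds say that $\lambda n_{\lambda l}=\xi n_{\lambda l}=\lambda n_l$. Modulo them, the third kind is equivalent to \eqref{eq_rel}. Thus $\tilde M$ is the quotient of
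\[ (V\otimes_{V_0}M)\oplus\bigoplus_{\lambda,l}Vn_{\lambda l} \]
by the $4gs$ elements $\lambda n_{\lambda l}-\lambda n_l$ and $\xi n_{\lambda l}-\lambda n_l$. These are linearly independent over $V$, because their components $\lambda n_{\lambda l}$ and $\xi n_{\lambda l}$ are. Consequently
\[ \frac{H_{\tilde M}}{H_V}=(1-gz)^2h(z)+2gs\,(z-2z^2). \]

\medskip\noindent\textit{The commutator system.}
Let $\Lie(\tilde M)$ be the free Lie algebra on the vector space $\tilde M$. The action of $\mathfrak g$ on $\tilde M$ extends to an action by derivations, and we form $\mathfrak l=\mathfrak g\ltimes\Lie(\tilde M)$. A homomorphism from $\mathfrak l$ to another Lie algebra is a homomorphism from $\mathfrak g$ together with a $\mathfrak g$-linear map from $\tilde M$. So $\mathfrak l$ is presented by the generators $x_i,y_i,\xi,n_l,n_{\lambda l}$, the relations $[x_i,y_j]=0$, and the relations \eqref{eq_split} read as brackets. Each of them is the bracket of two linear combinations of generators. By the Poincar\'e--Birkhoff--Witt theorem, the enveloping algebra of $\mathfrak l$ has Hilbert series $H_V/(1-H_{\tilde M})$.

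Finally, adjoin two generators $\zeta_1,\zeta_2$ which commute with all generators. Let $A^\ast$ be the span of all generators, and let $W$ be spanned by the forms $a\wedge b$ for which $[a,b]=0$ is one of the relations above. The forms involving $\zeta_1$ and $\zeta_2$ already have no common radical, so $(A,W)$ is a commutator system. The algebra $U_W$ is the polynomial ring in $\zeta_1,\zeta_2$ over the enveloping algebra of $\mathfrak l$. Hence $(\ast)$ holds, and
\[ \frac1{H_{U_W}}=(1-z)^2\Bigl(\frac1{H_V}-\frac{H_{\tilde M}}{H_V}\Bigr), \]
which is the claimed formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Choose $(A,W)$ by Proposition \ref{prop_encode}, and let $R_4=\bar Q$ and $R_5=R$ be the rings of Propositions \ref{prop_points} and \ref{prop_double}. The series $h(z)$ differs from $z^{1-d}H_G(z)$ by a Laurent polynomial. So \eqref{eq_P4} and \eqref{eq_P5} give the assertion, with
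\[ q(t)=-t^{1-2d}(1+t)(1-t^2)^2(1-gt^2)^2.\qedhere \]
\end{proof}

\section{Examples}\label{sec_ex}

We start with an algebra $G$ whose Hilbert series is transcendental over every field. It is a variant of an example of Shearer (\cite{Shearer}), modified so that all generators have degree one.

\begin{example}\label{ex_trans}
Let
\[ G=k\langle a,b,c\rangle/(ac-ca,\ bc^2-aba,\ b^2a,\ bcba). \]
In the degree-lexicographic order with $b>a>c$, the first two relations have the leading words $ac$ and $bc^2$, which do not overlap. So the algebra $G'$ defined by these two relations has the basis
\[ c^ia^{n_0}\,(bc^{\varepsilon_1}a^{n_1})\cdots(bc^{\varepsilon_r}a^{n_r}),\qquad i,r,n_l\geq0,\quad\varepsilon_l\in\{0,1\}. \]
Call such a word \textit{bad} if $n_l<n_{l+1}$ for some $l\geq1$. Multiplication by a letter on the left does not change the blocks in parentheses, except that it may add a new first one. Multiplication by $a$ or $b$ on the right raises $n_r$ or adds a new last block. Multiplication by $c$ on the right either changes $\varepsilon_r$ from $0$ to $1$, or changes it from $1$ to $0$ and raises both $n_{r-1}$ and $n_r$ by one. Hence the bad words span a two-sided ideal of $G'$, and it contains $b^2a$ and $bcba$. Conversely, $bc^{2n}=a^nba^n$ in $G'$, so
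\[ (bc^{\varepsilon}ba)\,c^{2n+\varepsilon'}a^j=bc^\varepsilon a^n\,bc^{\varepsilon'}a^{n+1+j}. \]
Thus every bad word lies in the ideal generated by $b^2a$ and $bcba$. The words with $n_1\geq\cdots\geq n_r$ therefore form a basis of $G$. By Euler's identity,
\[ H_G(z)=\frac1{(1-z)^2}\sum_{r\geq0}\frac{(z+z^2)^r}{(1-z)\cdots(1-z^r)}=\frac1{(1-z)^2}\prod_{n\geq1}\frac1{1-z^n-z^{n+1}}. \]
This function is meromorphic in the unit disc and has infinitely many poles in the interval $(0,1)$. So it is not algebraic. Theorem \ref{thm_main}, with $g=3$ and $d=4$, yields an Artinian Gorenstein algebra $R_5$ in five variables and a Laurent polynomial $p_5$ such that
\[ \frac{(1+t)^5}{P_{R_5}(t)}=p_5(t)-\frac{(1+t)(1-3t^2)^2}{t^7}\prod_{n\geq1}\frac1{1-t^{2n}-t^{2n+2}}. \]
\end{example}

\begin{proof}[Proof of Corollary \ref{cor_sharp}]
Rationality in codepth at most 3, and for Gorenstein rings of codimension 4, is proved in \cite{AKM}. The Artinian local rings $R_4$ and $R_5$ attached to Example \ref{ex_trans} have transcendental Poincar\'e series. Tensoring with $k[y]/(y^2)$ raises the embedding dimension by one, preserves the Gorenstein property, and divides the Poincar\'e series by $1-t$. This gives examples for all larger $c$.
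\end{proof}

\begin{example}
Let $\Delta$ be a finite simple graph with at least one edge and no isolated vertices. Let $A$ have a basis $f_1,\ldots,f_v$ indexed by the vertices, and let $W$ be spanned by the forms $f_i^\ast\wedge f_j^\ast$ for the edges $ij$. Theorem \ref{thm_mult} gives a Gorenstein ideal of codimension 5 with minimal generators $f_1,\ldots,f_v,\ldots$ such that the Koszul relation between $f_i$ and $f_j$ is a minimal syzygy exactly when $ij$ is an edge of $\Delta$.

For the complete graph, $U_W$ is a polynomial ring, so $1/H_{U_W}=(1-z)^v$. If $v=3$, the last summand in \eqref{eq_P4} is $(1+t)(3t^3-t^5)$. This agrees with the known correction to the Golod formula for rings of codepth 3 and class $\mathbf T$ (\cite{Avramov12}), where three generators multiply in the same way. For growing $v$, the right-hand sides of \eqref{eq_P4} and \eqref{eq_P5} are polynomials of degree $2v$. So even among the rational Poincar\'e series of Gorenstein rings of codimension 5, the degree of the denominator is unbounded.
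\end{example}

\begin{example}
Let $k=\Q$. Anick (\cite{Anick85}) showed that no algorithm can decide whether a quadratic algebra $G$, given by $g$ generators and $r$ independent relations, has global dimension at most two, or equivalently, whether $H_G=(1-gz+rz^2)^{-1}$.

The rings in Theorem \ref{thm_main} can be found effectively. The commutator system of Proposition \ref{prop_encode} is explicit. The data in Proposition \ref{prop_points} and the ideal $J$ in Proposition \ref{prop_double} can be found by enumeration, since they exist and their properties can be tested with Gr\"obner bases. Then $p_5$ and $q$ are given by Proposition \ref{prop_series}. Consequently, no algorithm can decide, given a homogeneous Gorenstein ideal $I\subset\Q[x_0,\ldots,x_4]$ of codimension 5 and a rational function, whether the Poincar\'e series of the quotient ring equals this function.
\end{example}

\begin{remark}
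Our Gorenstein examples are Artinian, and the construction relies on a reducible configuration of planes and curves. It does not decide whether the same behaviour occurs for Gorenstein domains of codimension 5, for instance for canonical rings of surfaces of general type.
\end{remark}

\end{document}
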